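\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notations}{Notations}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\renewcommand{\thesubsection}{\arabic{subsection}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\DD{{\mathcal D}}
\def\KK{{\mathcal K}}
\def\id{{\mathrm{id}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{A distortion criterion for $C^r$ diffeomorphisms\\ of the circle and the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\DD^rM$ be the group of compactly supported, orientation-preserving $C^r$ diffeomorphisms of the circle or the line. For $3\le r\le\infty$, we show that $f$ is distorted in $\DD^rM$ if and only if the total variation of $\log Df^n$ is $o(n)$. In particular, every $C^r$ circle diffeomorphism with irrational rotation number is distorted in $\DD^rS^1$. It follows that, for $2\le r<s\le\infty$, a $C^s$ diffeomorphism distorted in class $C^r$ is also distorted in class $C^s$. This answers a question of A.~Navas for these manifolds and exponents. We also determine the distorted elements of $\DD^1M$.
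\end{abstract}

Let $M$ be the circle $S^1=\R/\Z$ or the line $\R$. For $r$ a positive integer or $\infty$, let $\DD^rM$ be the group of orientation-preserving $C^r$ diffeomorphisms of $M$ with compact support. An element $f$ is \emph{distorted} in $\DD^rM$ if it lies in a finitely generated subgroup where the word length of $f^n$ is $o(n)$. For $r\ge2$ there is an obstruction. The quantity $\Var(f)=\int_M|D\log Df|$ is subadditive and invariant under inversion, so the \emph{asymptotic variation}
$$V(f)=\lim_{n\to\infty}\tfrac1n\Var(f^n),$$
studied in \cite{Na4,EN1}, vanishes on distorted elements.

D.~Calegari and M.~Freedman \cite{CF} showed that irrational rotations are distorted in class $C^1$, and A.~Avila \cite{Av} did so in class $C^\infty$. A.~Navas \cite{Na2,Na3} asked whether, given $r<s$, a $C^s$ diffeomorphism can be distorted in class $C^r$ and undistorted in class $C^s$. He found such examples on the interval for $(r,s)=(1,2)$, and L.~Dinamarca and M.~Escayola \cite{DE} extended this to $1<r<2$. At the other end, H.~Eynard-Bontemps and E.~Militon \cite{EM} described the distorted elements of $\DD^\infty M$. The problem has been taken up again in the recent preprint \cite{EN2}. We prove that, from class $C^3$ on, the asymptotic variation is the only obstruction:

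\begin{theoremA}
For $3\le r\le\infty$, an element $f$ of $\DD^rM$ is distorted in $\DD^rM$ if and only if $V(f)=0$. This is the case whenever $M=S^1$ and $f$ has an irrational rotation number.

Consequently, for $2\le r<s\le\infty$, an element of $\DD^sM$ is distorted in $\DD^rM$ if and only if it is distorted in $\DD^sM$.
\end{theoremA}

Part of the argument also applies in class $C^1$, where the answer is different:

\begin{theoremB}
An element of $\DD^1M$ is distorted in $\DD^1M$ if and only if it has no hyperbolic periodic point.
\end{theoremB}

The stable word length $\lim|f^n|/n$ is homogeneous and invariant under conjugacy. So the task is the following:

\medskip
\emph{Given $f$ with $V(f)=0$, find conjugates of large powers of $f$ that are short words in finitely many diffeomorphisms, without losing any derivative.}
\medskip

We first show that elements close enough to a given compact set have a word length that can be bounded in advance (Lemma \ref{l:storage}). This relies on J.~Mather's simplicity theorem, on Avila's commutator trick and on a Baire category argument.

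When $f$ has fixed points, we follow the scheme of H.~Eynard's work on commuting diffeomorphisms \cite{Ey}. One cuts $M$ at the points where $f$ is flat, works on each piece with the Szekeres vector fields, and controls these by sums along orbits that are small near the fixed points (Lemma \ref{l:szek}). Here the scheme yields conjugates of $f$ that tend to the identity in the $C^r$ topology (Lemma \ref{l:conj}).

When the rotation number is irrational, we do not try to conjugate $f$ close to a rotation. We conjugate it to a rotation composed with a diffeomorphism $u$ of very small support (Lemma \ref{l:normal}). A power of this map involves many rotated copies of $u$. The main new step is to reorder them according to their position on the circle. This gives a short word in three letters, all of which become close to a fixed compact set after a single projective magnification (Lemma \ref{l:word}).

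\begin{remarks}
(\emph{i}) The case $r=\infty$ of Theorem A is due to Eynard-Bontemps and Militon \cite{EM}, whose method goes through conjugates close to isometries. We do not use their results.

(\emph{ii}) We do not describe the distorted elements of $\DD^2M$, a group not covered by Mather's theorem. This does not affect the last assertion of Theorem A, which includes $r=2$. Non-integer exponents and the closed interval $[0,1]$ are not treated.
\end{remarks}

\begin{notations}
We write $\|v\|_r$ for the supremum of $|D^lv|$, $0\le l\le r$, on the domain of $v$, and $\langle x\rangle$ for the distance from $x\in\R$ to $\Z$. If $J\subset M$ is a compact interval, $\DD^r_J$ is the group of elements of $\DD^rM$ supported in $J$. With the $C^r$ topology, $\DD^r_J$ and $\DD^rS^1$ are Polish groups. A \emph{gap} of a diffeomorphism with fixed points is a component of the complement of its fixed set. A fixed point of $f$ is \emph{$r$-flat} if $f$ and $\id$ have the same $r$-jet there.
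\end{notations}

\subsection{The results of Szekeres, Yoccoz and Mather}

We recall the results we rely on, and prove one estimate. Proofs of the first theorem can be found in \cite{Sz,Ko,Yo2}; see also \cite{Ey}.

\begin{theorem}[Szekeres, Kopell]\label{t:szek}
Let $f$ be a $C^r$ diffeomorphism of $[p,q)$, $r\ge2$, whose only fixed point is $p$. Then $f$ is the time-one map of a unique $C^1$ vector field $\nu$ on $[p,q)$, and $\nu$ is $C^{r-1}$ on $(p,q)$. If $Df(p)=1$ and $\gamma$ is the one of $f^{\pm1}$ that moves points towards $p$, then
$$|\nu|=\lim_{k\to\infty}\frac{|\gamma-\id|\circ\gamma^k}{D\gamma^k}.$$
\end{theorem}

A primitive $t$ of $1/|\nu|$ will be called a \emph{Szekeres time} of $f$ at $p$. It is an increasing $C^r$ diffeomorphism from $(p,q)$ to $\R$, and $t\circ f=t\pm1$. Assume $Df(p)=1$. For $x,x'\in(p,q)$, the displacements of $\gamma$ at $\gamma^k(x)$ and $\gamma^k(x')$ have a ratio tending to $1$, because these points stay a bounded number of fundamental domains apart. Hence
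\begin{equation}\label{e:series}
\log Dt(x)-\log Dt(x')=\sum_{i\ge0}\bigl(\log D\gamma(\gamma^ix)-\log D\gamma(\gamma^ix')\bigr).
\end{equation}

\begin{definition}
An element of $\DD^2M$ with fixed points is \emph{flowable} if its derivative is $1$ at each of them and if, on each gap, the vector fields given by Theorem \ref{t:szek} at the two ends coincide.
\end{definition}

\begin{theorem}[Eynard-Bontemps, Navas \cite{EN1}]\label{t:EN}
Let $f$ be a $C^2$ diffeomorphism of $[p,q]$ with no interior fixed point and with $Df(p)=Df(q)=1$. Its asymptotic variation vanishes if and only if its two Szekeres vector fields coincide on $(p,q)$.
\end{theorem}

At a fixed point $p$ of $f\in\DD^2M$ we have $\Var(f^n)\ge n|\log Df(p)|$. Also, $V$ cannot increase under restriction to an invariant interval. Thus \emph{if $f$ has fixed points and $V(f)=0$, then $f$ is flowable}.

The next lemma is a $C^r$ counterpart of the bounds on Szekeres fields in \cite{Ey} and \cite{Yo2}. The fixed point is allowed to stay away from the region where the limit map moves points.

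\begin{lemma}\label{l:szek}
Let $2\le r<\infty$ and $0<10\eps<\rho$. Let $Y$ be a smooth vector field on $\R$ which is zero on $(-\infty,0]$, positive on $(0,\infty)$ and equal to $\eps$ on $[\rho/2,\infty)$, and let $P$ be its time-one map. Let $p_j\in[-\rho,0)$, and let $g_j$ be a $C^r$ diffeomorphism of $[p_j,\infty)$ with $Dg_j(p_j)=1$, $g_j>\id$ on $(p_j,\infty)$ and $g_j=P$ on $[\rho,\infty)$. Let $t_j$ be its Szekeres time vanishing at $2\rho$.

If $\|g_j-P\|_r\to0$, then $\eps t_j+2\rho-\id$ tends to $0$ in the $C^r$ norm on $[2\rho,\infty)$.
\end{lemma}

\begin{proof}
The function in question is $\eps$-periodic, so we work on $I=[2\rho,2\rho+\eps]$. Write $\gamma=g_j^{-1}$. The constants $C$ below do not depend on $i$ or $j$. The intervals $\gamma^iI$, $i\ge0$, have disjoint interiors, so their lengths add up to at most $4\rho$. Hence $\log D\gamma^i$ has bounded oscillation on $I$, and $D\gamma^i\le C|\gamma^iI|$ there.

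Suppose that $|D^l\gamma^i|\le C|\gamma^iI|$ on $I$ for all $i$ and $1\le l\le k$, where $k\le r-1$. By the chain rule, for $1\le l\le k$,
\begin{equation}\label{e:term}
|D^l(\log D\gamma\circ\gamma^i)|\le C\,|\gamma^iI|\,\max_{1\le m\le l}\ \sup_{\gamma^iI}|D^m\log D\gamma|\quad\text{on }I.
\end{equation}
Summing shows that the derivatives of $\log D\gamma^i$ of orders $1$ to $k$ are bounded. Since $D\gamma^i=\exp\log D\gamma^i$, we get $|D^{k+1}\gamma^i|\le C|\gamma^iI|$. By induction, \eqref{e:term} holds for all $l\le r-1$. So the series \eqref{e:series} can be differentiated $r-1$ times.

Given $\delta>0$, choose $i_0$ with $P^{-i_0}I\subset(0,\delta)$. For large $j$, all the intervals $\gamma^iI$ with $i\ge i_0$ lie in $(p_j,\delta)$. The map $P$ is the identity on $(-\infty,0]$. Hence the last factor in \eqref{e:term}, and with it the tail $i\ge i_0$ of the differentiated series, is as small as we wish when $\delta$ is small and $j$ is large. The first $i_0$ terms converge to the corresponding terms for $P$.

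The Szekeres field of $P$ is $Y$, which is constant on $I$. Therefore $D\log Dt_j\to0$ in $C^{r-2}(I)$. We conclude using $t_j(2\rho)=0$ and $t_j(2\rho+\eps)=1$.
\end{proof}

The estimates for irrational rotation numbers are taken from \cite{Yo1}.

\begin{theorem}[Yoccoz]\label{t:yoccoz}
Let $g$ be a lift of a $C^r$ circle diffeomorphism, $3\le r<\infty$, with irrational translation number. Let $p_n/q_n$ be the convergents of this number, and put $m_n(x)=|g^{q_n}(x)-x-p_n|$ and $M_n=\max m_n$. Then $M_n\to0$ and $Dg^{q_n}\to1$ uniformly. Moreover, there is a constant $C$ such that
$$|D^l\log Dg^i(x)|\le C\bigl(M_n^{1/2}/m_n(x)\bigr)^l$$
for all $n$, all $x$, $0\le i\le q_{n+1}$ and $1\le l\le r-1$.
\end{theorem}

Finally, we need one algebraic fact \cite{Ma,Th,Ep}.

\begin{theorem}[Mather, Thurston, Epstein]\label{t:mather}
For $1\le r\le\infty$ and $r\ne2$, the group $\DD^r\R$ is simple. In particular it is perfect.
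\end{theorem}

\subsection{Word length near a compact set}

In this section $r\neq2$, and $G$ is either $\DD^rS^1$ or $\DD^r_J$ for a compact interval $J\subset M$.

\begin{lemma}\label{l:storage}
\begin{enumerate}
\item Every countable subset of $G$ lies in a finitely generated subgroup of $\DD^rM$.
\item Let $\KK\subset G$ be compact. There exist neighbourhoods $V_k$ of $\KK$ in $G$ and positive integers $L_k$, $k\ge1$, with the following property. For every sequence $e_k\in V_k$, there is a finite subset of $\DD^rM$ with respect to which $e_k$ has word length at most $L_k$ for all $k$.
\end{enumerate}
\end{lemma}

Storing small diffeomorphisms in disjoint intervals, and recovering their commutators, is the method of \cite{CF,Av}. In class $C^\infty$ it is combined with theorems that write a small element as a product of commutators of small elements. We replace these by a use of Pettis' theorem, familiar from the theory of automatic continuity \cite{RS}.

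\begin{proof}
We start with $G=\DD^r_J$. Choose a compact interval $J'$ containing $J$ in its interior. Choose a smooth diffeomorphism $T$, supported in a compact interval $I$, such that the intervals $T^iJ'$, $i\in\Z$, are pairwise disjoint. Let $O$ be an open interval that contains $J'$ and misses $T^iJ'$ for $i\ne0$. Let $S\in\DD^\infty M$ fix $J'$ pointwise and send $I$ into $O$.

For $i\ge1$, let $U_i$ be an open neighbourhood of $\id$ in $\DD^r_{J'}$ such that $\|T^i\alpha T^{-i}-\id\|_{\min(r,i)}\le2^{-i}$ for all $\alpha\in U_i$. Given $\alpha_i,\beta_i\in U_i$, the infinite products
$$A=\prod_{i\ge1}T^i\alpha_iT^{-i},\qquad B=\prod_{i\ge1}T^i\beta_iT^{-i}$$
belong to $\DD^rM$. The element $\hat\alpha_i=T^{-i}AT^i$ is the product of $\alpha_i$ and of a diffeomorphism supported in $I\setminus O$. The element $\hat\beta_i=ST^{-i}BT^iS^{-1}$ is the product of $\beta_i$ and of a diffeomorphism supported in $O\setminus J'$. These two extra factors commute with each other and with $\DD^r_{J'}$. Hence
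\begin{equation}\label{e:comm}
[a\alpha_i^m,b\beta_i^m]=[a\hat\alpha_i^m,b\hat\beta_i^m]\qquad\text{for all }a,b\in\DD^r_{J'},\ m\in\Z.
\end{equation}

Let $H\cong\DD^r\R$ be the group of diffeomorphisms with compact support in the interior of $J'$. Consider the commutators $[\varphi^1,\psi^1]$, where $(\varphi^s)$ and $(\psi^s)$ are one-parameter subgroups of $H$ that are continuous in $\DD^r_{J'}$. They generate a nontrivial normal subgroup of $H$, which is $H$ by Theorem \ref{t:mather}. So a countable subset of $H$ lies in the group generated by a sequence of such commutators $[\varphi_i^1,\psi_i^1]$. Take $\alpha_i=\varphi_i^{1/m_i}$ and $\beta_i=\psi_i^{1/m_i}$, with $m_i$ so large that both are in $U_i$. By \eqref{e:comm}, the subset lies in $\langle A,B,S,T\rangle$. This proves the first assertion for $H$, which contains $G$.

We now prove the second assertion for $\KK=\{\id\}$. Fix a countable set $\Delta\subset H$ that is dense in $\DD^r_{J'}$, and a finite set $\Sigma$ generating a group that contains $\Delta$. By Theorem \ref{t:mather}, every element of $G$ is a product of commutators in $\DD^r_{J'}$. By Baire's theorem there is an integer $N$ such that the products of $N$ commutators form a non-meagre subset $E$ of $G$.

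Given $k$, let $U$ be the intersection of the $U_i$ for $2N(k-1)<i\le2Nk$. As $\Delta U=\DD^r_{J'}$, the set $E$ is the union of the countably many analytic sets
$$E_{a,b}=G\cap\Bigl\{\prod_{s=1}^N[a_s\alpha_s,b_s\beta_s]\ ;\ \alpha_s,\beta_s\in U\Bigr\},\qquad a,b\in\Delta^N.$$
One of them is non-meagre; we fix it. Analytic sets have the Baire property, so by Pettis' theorem \cite[9.9 and 21.6]{Ke} the set $V_k=E_{a,b}E_{a,b}^{-1}$ is a neighbourhood of $\id$ in $G$.

An element $e_k\in V_k$ is written with $2N$ pairs $(\alpha,\beta)\in U^2$. We give them the indices $2N(k-1)<i\le2Nk$, and form $A$ and $B$ from all the $e_k$ together. By \eqref{e:comm}, the length of $e_k$ with respect to $\Sigma\cup\{A,B,S,T\}$ is bounded in terms of $N$, $k$ and the $\Sigma$-lengths of $a$ and $b$. None of these depends on the sequence $(e_k)$.

Next let $G=\DD^rS^1$. Using a cut-off function, every $e$ near $\id$ can be written $e'e''$, where $e'$ and $e''$ are supported in two fixed compact intervals and tend to $\id$ with $e$. Since $G$ is generated by any neighbourhood of $\id$, both results extend to $G$.

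Finally, let $\KK$ be any compact set. For each $k$, cover it by the interiors of finitely many left translates of the neighbourhood $V_k$ of $\id$ just obtained. The countably many translating elements lie in one finitely generated group. It remains to increase $L_k$ by the largest length of those used at step $k$.
\end{proof}

\begin{lemma}\label{l:criterion}
Let $f\in G$, let $\KK\subset G$ be compact and let $C>0$. Assume that for every integer $K\ge1$ and every neighbourhood $V$ of $\KK$, there is an integer $N\ge1$ such that $f^{KN}$ is conjugate in $G$ to a word of length at most $CN$ in three elements of $V$. Then $f$ is distorted in $\DD^rM$.
\end{lemma}

\begin{proof}
Take $V_k$ and $L_k$ from Lemma \ref{l:storage}, and apply the assumption with $V=V_k$ and $K=kL_k$. This gives integers $N_k$, conjugating maps $h_k$ and three sequences of letters. By Lemma \ref{l:storage}, some finitely generated group contains $f$, all the $h_k$ and all the letters, and those of step $k$ have length at most $L_k$. The stable length $\ell$ of $f$ in this group satisfies $kL_kN_k\,\ell\le CN_kL_k$ for every $k$. So $\ell=0$.
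\end{proof}

\begin{proof}[Proof of Theorem B]
The quantity $\sup|\log Df|$ is subadditive and invariant under inversion. So an element with a hyperbolic periodic point is undistorted.

Assume that $f$ has none, and let $g=f^K$. An ergodic invariant measure of $g$ either sits on a periodic orbit, or is the unique invariant measure of a circle map with irrational rotation number. In both cases its Lyapunov exponent is zero; in the second, $Dg^n$ would otherwise tend uniformly to $0$ or $\infty$. Hence $\frac1n\log Dg^n\to0$ uniformly.

Following \cite{Na1}, let $h_n$ be a diffeomorphism of $S^1$, or of a compact interval containing the support of $f$, such that $\log Dh_n-\frac1n\sum_{i<n}\log Dg^i$ is constant. In the second case, extend $h_n$ with support in a fixed larger interval. Then
$$\log D(h_ngh_n^{-1})\circ h_n=\tfrac1n\log Dg^n .$$
So Lemma \ref{l:criterion} applies with $N=1$, taking for $\KK$ the group of rotations, or $\{\id\}$ if $M=\R$.
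\end{proof}

\subsection{Irrational rotation numbers}

Let $g$ be a lift of a $C^r$ circle diffeomorphism, $3\le r\le\infty$, with irrational translation number $\beta$. Let $R$ be the translation, or the rotation, by $\beta$. For the indices $n$ such that $q_n\beta<p_n$, we abbreviate
$$q=q_n,\qquad q'=q_{n-1},\qquad \alpha=q'\beta-p_{n-1},\qquad \alpha'=p_n-q\beta .$$
Then $0<\alpha'<\alpha$ and $q\alpha+q'\alpha'=1$. All limits in this section are taken along a sequence of such indices for which $\alpha'/\alpha$ converges to some $\theta\in[0,1]$.

Any $(i,p)\in\Z^2$ can be written $j(q',p_{n-1})+l(q,p_n)$ with integers $j,l$. Setting $\delta=i\beta-p$, one finds $j=i\alpha'+q\delta$ and $l=i\alpha-q'\delta$. Therefore
\begin{equation}\label{e:lattice}
|j|,\ |l|\le1+q|\delta|\qquad\text{whenever }|i|\le q.
\end{equation}

\begin{lemma}\label{l:normal}
For large $n$, the circle map $g$ is $C^r$ conjugate to $R\circ u$, where $u$ is supported in the arc $[-4\alpha,4\alpha]$. Moreover, the maps $y\mapsto u(\alpha y)/\alpha$ tend to the identity in $C^r([-4,4])$.
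\end{lemma}

The idea of gathering all the nonlinearity of $g$ in one short interval comes from Yoccoz's proof of the density of linearizable diffeomorphisms \cite{Yo2}.

\begin{proof}
Let $A=g^{q'}-p_{n-1}$, $B=g^q-p_n$ and $m=A(0)$. For a map $\gamma$ of $\R$, write $\hat\gamma(y)=\gamma(my)/m$. Let $\tau$ be the translation number on the group $\langle A,B\rangle=\{g^i-p\}$. By Denjoy's theorem, an increasing homeomorphism conjugates each $\gamma$ in this group to the translation by $\tau(\gamma)$.

By Theorem \ref{t:yoccoz}, $DA$ and $DB$ tend to $1$. So $m_{n-1}(my)/m\to1$ uniformly for bounded $y$. The same theorem then shows that the derivatives of $\hat A$ and $\hat B$ of orders $2$ to $r$ tend to $0$ on compact sets. Thus $\hat A\to\id+1$ in the local $C^r$ topology.

Since $A^{-1}<B<\id$, every subsequence has a further subsequence along which $\hat B\to\id-\theta'$ for some $\theta'$. The map $A^jB^l$ lies above or below $\id$ according to the sign of $j-l\alpha'/\alpha$. Passing to the limit for all $j,l$ gives $\theta'=\theta$. Hence, for fixed $j,l$ and $\gamma=A^jB^l$,
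\begin{equation}\label{e:renorm}
\hat\gamma-\id-\tau(\gamma)/\alpha\longrightarrow0\quad\text{in the local $C^r$ topology.}
\end{equation}

Let $W=[-3m,3m]$. Fix a smooth function $\chi_0\colon\R\to[0,1]$, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Put $\chi(x)=\sum_{p\in\Z}\chi_0((x-p)/m)$. Define $\varphi$ on $W+\Z$ by $\varphi(x+p)=p+\alpha x/m$ for $x\in W$.

Any $q$ consecutive points of an orbit of $R$ cut the circle into arcs of length at most $\alpha+\alpha'<2\alpha$. So any $q$ consecutive points of an orbit of $g$ meet $[A^{-1}(0),A(0)]+\Z$, where $\chi=1$ for large $n$. It follows that the weights
$$w_i(x)=\chi(g^ix)\prod_{0\le s<i}\bigl(1-\chi(g^sx)\bigr)$$
vanish for $i\ge q$ and add up to $1$. Set
$$h(x)=\sum_{i\ge0}w_i(x)\bigl(\varphi(g^ix)-i\beta\bigr),\qquad h_1=h\circ g-\beta .$$
These maps are $C^r$, commute with the unit translation, and satisfy
\begin{equation}\label{e:rec}
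h=\chi\varphi+(1-\chi)h_1 .
\end{equation}

Let us estimate $h_1$ on $W$. Its expression only involves the elements $\gamma=g^i-p$ with $1\le i\le q$ and $\gamma(W)\cap W\ne\emptyset$. As $W\subset[A^{-4}(0),A^4(0)]$ for large $n$, they satisfy $|\tau(\gamma)|\le8\alpha$. By \eqref{e:lattice}, they are of the form $A^jB^l$ with $|j|,|l|\le9$. For $x=my$ and $\gamma(x)\in W$, we have
$$\varphi(g^ix)-i\beta=\alpha\bigl(\hat\gamma(y)-\tau(\gamma)/\alpha\bigr).$$
The weights are products of a bounded number of functions $\chi_0\circ\hat\gamma$ and $1-\chi_0\circ\hat\gamma$, so their derivatives in $y$ up to order $r$ are bounded independently of $n$. They add up to $1$. Thus \eqref{e:renorm} gives $h_1(my)/\alpha\to y$ in $C^r([-3,3])$. By \eqref{e:rec}, the same holds for $h$.

In particular $Dh>0$ on $W+\Z$ for large $n$. Near any other point, \eqref{e:rec} reads $h=h\circ g-\beta$. Every forward orbit meets $W+\Z$, so $Dh>0$ everywhere. Therefore $h$ induces a $C^r$ diffeomorphism of the circle, and $hgh^{-1}=R\circ u$ with $u=h_1\circ h^{-1}$. This map is the identity outside $h(W)\subset[-4\alpha,4\alpha]$, and the convergence follows from that of $h$ and $h_1$.
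\end{proof}

Identify $S^1$ once and for all with the projective line $\R\cup\{\infty\}$. Let $\KK_0$ be the compact set of projective maps $y\mapsto y+s$, $|s|\le1$.

\begin{lemma}\label{l:word}
For every neighbourhood $V$ of $\KK_0$ in $\DD^rS^1$, there is $N\ge1$ such that $g^N$ is conjugate to a word of length at most $300N$ in three elements of $V$.
\end{lemma}

\begin{proof}
Take $n$ large, $u$ as in Lemma \ref{l:normal}, and $N=\lfloor q/20\rfloor$. Note that $16N\alpha<1$. We have
$$(Ru)^N=R^Nu_{N-1}\cdots u_1u_0,\qquad u_i=R^{-i}uR^i,$$
and $u_i$ is supported within $4\alpha$ of the point $-i\beta$. So $u_i$ and $u_{i'}$ commute unless $\langle(i-i')\beta\rangle\le8\alpha$.

Consider the pairs $(i,p)\in\Z^2$ with $0<i<N$ and $|i\beta-p|\le8\alpha$. The determinant of two of them is an integer of absolute value at most $16N\alpha$, hence zero. They are therefore multiples of a single primitive pair $(d,p_*)$, and $\langle d\beta\rangle\le8\alpha$. If there is no such pair, put $d=N$. In both cases, factors whose indices differ modulo $d$ commute.

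We can thus group the factors by residue class, keep the indices decreasing within each class, and order the classes as we like. We order the classes $0\le c<d$ by the position of the point $-c\beta$ along the circle. Let $i_1,\dots,i_N$ be the resulting list of indices, and look at the points $-i_s\beta$.

The steps within classes have total length at most $8\alpha N$. A step from the last index $c$ of one class to the first index of the next class $c'$ has length at most $\langle(c-c')\beta\rangle$ plus $8\alpha$ times the size of the class $c'$. The terms $\langle(c-c')\beta\rangle$ add up to at most $1$. Hence
$$\sum_{s<N}\langle(i_s-i_{s+1})\beta\rangle\le16\alpha N+1\le2 .$$

Now
$$(Ru)^N=R^{N-i_1}\,u\,R^{i_1-i_2}\,u\cdots u\,R^{i_N}.$$
Let $a$ and $b$ be the rotations by $\alpha$ and $-\alpha'$. By \eqref{e:lattice}, for $|i|\le q$ the rotation $R^i$ is a word of length at most $2+2q\langle i\beta\rangle$ in $a$ and $b$. So $(Ru)^N$ is a word in $a,b,u$ of length at most
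$$N+2(N+1)+2q\bigl(2+\tfrac12+\tfrac12\bigr)\le300N .$$

It remains to conjugate the three letters by the diffeomorphism
$$Z\colon\R/\Z\to\R\cup\{\infty\},\qquad Z(x)=\frac{\tan\pi x}{\pi\alpha}.$$
It turns the rotation by $s$ into
$$y\longmapsto\frac{y+\tan(\pi s)/(\pi\alpha)}{1-\pi\alpha\tan(\pi s)\,y}.$$
Thus $ZaZ^{-1}$ and $ZbZ^{-1}$ tend to $y\mapsto y+1$ and $y\mapsto y-\theta$ in $\mathrm{PSL}_2(\R)$, hence in $\DD^\infty S^1$. Moreover, $Z(\alpha y)\to y$ with all derivatives on compact sets. By Lemma \ref{l:normal}, $ZuZ^{-1}\to\id$ in $\DD^rS^1$. So the three letters lie in $V$ for large $n$.
\end{proof}

\subsection{Conjugacy near the fixed points}

In this section $2\le r<\infty$ and $f\in\DD^rM$ is flowable. Each gap carries a Szekeres time $t$, well defined up to a constant. A fixed point that is not $r$-flat is isolated, since $f-\id$ vanishes there to a finite order $k$, with $2\le k\le r$.

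We first construct coordinates that lead from a fixed point to a multiple of the Szekeres time, and in which $f$ is close to the identity. The next lemma is stated on the right of a fixed point; its mirror image holds on the left. The use of points where $|f-\id|$ reaches a running maximum is borrowed from \cite{Se,BE}.

\begin{lemma}\label{l:exit}
Given $\rho,\eta>0$, the following holds for every sufficiently small $\eps>0$.
\begin{enumerate}
\item Let $a$ be an $r$-flat fixed point such that $f\neq\id$ on every right neighbourhood of $a$. There is a gap $(p,q)$ with $a\le p<a+\rho$ that has the following property. For every $t_0\in\R$, there is a $C^r$ diffeomorphism $h\colon[a,q)\to[a,\infty)$, with the same $r$-jet as $\id$ at $a$, such that $\|hfh^{-1}-\id\|_r<\eta$ and the point $c=h^{-1}(a+5\rho)$ satisfies
\begin{equation}\label{e:exit}
c\in(p,q),\qquad t(c)<t_0,\qquad h-\eps t\ \text{ is constant on }[c,q).
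\end{equation}
\item Let $(p,q)$ be a gap such that $p$ is not $r$-flat, and let $t_0\in\R$. For every large enough $\lambda$, there is a $C^r$ diffeomorphism $h\colon[p,q)\to[0,\infty)$, equal to $\lambda(x-p)$ near $p$, such that $\|hfh^{-1}-\id\|_r<\eta$ and $c=h^{-1}(5\rho)$ satisfies \eqref{e:exit}.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Y$ and $P$ as in Lemma \ref{l:szek}, with $Y$ equal to $\eps$ times a fixed field and $\eps$ so small that $\|P^{\pm1}-\id\|_r<\eta/2$. We treat gaps on which $f>\id$. For the others, replace $P$ by $P^{-1}$ and apply Lemma \ref{l:szek} to the inverse maps. Write $v=f-\id$, and fix a smooth function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

In both cases we will find increasing affine maps $\varphi_j$, and diffeomorphisms $g_j$ of half-lines, such that:
\begin{itemize}
\item $g_j=\varphi_jf\varphi_j^{-1}$ on the part $y\le0$ of its domain;
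\item $g_j>\id$ on $[0,\infty)$, $g_j=P$ on $[\rho/2,\infty)$, and $\|g_j-P\|_r\to0$;
\item the gap $(p,q)$ containing $\varphi_j^{-1}(0)$ satisfies $\varphi_j(p)\in[-\rho,0)$.
\end{itemize}
Let us first see how to use them. Extend $\varphi_j$ from the left of $\varphi_j^{-1}(0)$, by equivariance, to a $C^r$ conjugacy $h_j$ from $f$ to $g_j$ defined up to $q$. By the uniqueness in Theorem \ref{t:szek}, $t_j\circ h_j-t$ is constant, where $t_j$ is the Szekeres time of Lemma \ref{l:szek}.

Let $\Psi_j$ be the identity on $(-\infty,2\rho]$ and $\eps t_j+2\rho$ on $[3\rho,\infty)$, with a fixed cut-off function interpolating in between. By Lemma \ref{l:szek}, $\|\Psi_j-\id\|_r\to0$. So for large $j$, the diffeomorphism $H_j=\Psi_j\circ h_j$ satisfies $\|H_jfH_j^{-1}-\id\|_r<\eta$, and $H_j-\eps t$ is constant where $H_j\ge4\rho$.

\emph{Case 1.} Choose points $x_j$ decreasing to $a$ such that
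$$d_j:=|v(x_j)|=\max_{[a,x_j]}|v|>0 .$$
Passing to a subsequence, we may assume that the sign of $v(x_j)$ is constant, say positive. Let $\eta_j$ be the maximum of $|D^rv|$ on $[a,2x_j-a]$, and put $w_j=(d_j/\eta_j)^{1/r}$. By flatness, $\eta_j\to0$ and $w_j\le x_j-a$.

The function $y\mapsto v(x_j+w_jy)/d_j$ is bounded by $1$ on $[-1,0]$, and its $r$-th derivative is bounded by $1$ on $[-1,1]$. Hence its $C^r$ norm on $[-1,1]$ is bounded by a constant depending only on $r$. In particular it is positive on $[0,\sigma]$, for some $\sigma\in(0,1)$ independent of $j$. Set $\varphi_j(x)=x-x_j$ and
$$g_j(y)=P(y)+\chi\bigl(y/(\sigma w_j)\bigr)\,v(x_j+y),\qquad y\ge a-x_j .$$
The second term has $C^r$ norm $O(d_jw_j^{-r})=O(\eta_j)$ on $y\ge0$. It tends to $0$ in the $C^r$ norm on $y\le0$, by flatness. So the three conditions hold for large $j$.

Fix a large $j$, with $x_j<a+\rho$; this fixes the gap. Take $h=x_j+H_j\circ f^n$. It has the $r$-jet of $\id$ at $a$, and $hfh^{-1}$ does not depend on $n$. Finally, $t(c)\to-\infty$ as $n\to+\infty$.

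\emph{Case 2.} Here the index is $\lambda\to\infty$. Set $\varphi_\lambda(x)=\lambda(x-p)-\rho$ and $v_\lambda=\lambda\,v\circ\varphi_\lambda^{-1}$. Since $v(p)=Dv(p)=0$, we have $v_\lambda\to0$ in $C^r([-\rho,\rho])$. So
$$g_\lambda(y)=P(y)+\chi(2y/\rho)\,v_\lambda(y),\qquad y\ge-\rho,$$
satisfies the three conditions. We take $h=\rho+H_\lambda$, and it remains to check that $c\to p$.

Let $k$ be the order of $v$ at $p$, and let $\delta=\lambda^{1-k}$. For some $C>1$, we have $\delta/C\le v_\lambda\le C\delta$ on $[0,\rho]$. So $\id+v_\lambda$ needs at least $\rho/(C\delta)$ iterations to send $0$ beyond $\rho$.

On the other hand, put $y_0=\rho/(4C^2)$. The map $g_\lambda$ sends $0$ beyond $y_0$ in at most $\rho/(4C\delta)+1$ iterations. As $g_\lambda\ge P$, it then reaches $5\rho$ in a number of iterations bounded independently of $\lambda$.

For large $\lambda$, the orbit of $0$ under $g_\lambda$ therefore passes $5\rho$ before its orbit under $\id+v_\lambda$ passes $\rho$. This gives $c\le h_\lambda^{-1}(5\rho)\le p+2\rho/\lambda$.
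\end{proof}

The next lemma was known in class $C^\infty$ \cite{EM}. We need it in finite regularity, with no loss of derivative.

\begin{lemma}\label{l:conj}
For every $\eta>0$ there is $h\in\DD^rM$ such that $\|hfh^{-1}-\id\|_r\le\eta$. If $M=\R$, one can take $h$ supported in the convex hull of the support of $f$.
\end{lemma}

\begin{proof}
We first explain how to join two coordinates across a gap. Let $\ell\ge\ell_0>0$, and let $\eps,\eps'$ be positive and small in terms of $\ell_0$ and $\eta$. On $[0,\ell]$ consider the vector fields
$$X_\kappa(y)=\bigl(\eps+(\eps'-\eps)\chi_1(y/\ell)\bigr)\bigl(1-\kappa\chi_2(y/\ell)\bigr),\qquad0\le\kappa<1.$$
Here $\chi_1,\chi_2\colon\R\to[0,1]$ are fixed smooth functions: $\chi_1$ goes from $0$ to $1$ within $[1/4,3/4]$, and $\chi_2$ is supported in that interval and has maximum $1$. Extend $X_\kappa$ by constants outside $[0,\ell]$. Its time-$\pm1$ maps are $\eta$-close to $\id$ in the $C^r$ norm, uniformly in $\kappa$. The time it takes to cross $[0,\ell]$ is continuous in $\kappa$, is at most $\ell/\min(\eps,\eps')$ for $\kappa=0$, and tends to infinity as $\kappa\to1$.

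Suppose that a gap $(p,q)$ has a coordinate from Lemma \ref{l:exit} on its left, with data $(\eps,c)$, and one on its right, with data $(\eps',c')$. Suppose also that
\begin{equation}\label{e:time}
t(c')-t(c)\ge\ell/\min(\eps,\eps').
\end{equation}
Choose $\kappa$ so that the crossing time is $t(c')-t(c)$. Map $[c,c']$ onto an interval of length $\ell$ by following $X_\kappa$, with $t$ as the time parameter. Up to translations, this coordinate agrees with the left one over several fundamental domains after $c$, and with the right one over several fundamental domains before $c'$. So the three fit together into one $C^r$ coordinate, in which $f$ is $\eta$-close to the identity. We call $[c,c']$ a \emph{bridge} of length $\ell$.

Let $F$ be the set of $r$-flat fixed points, and assume first that $F\ne\emptyset$. The set of points where $|D^l(f-\id)|\ge\eta$ for some $l\le r$ is compact and misses $F$. So it meets only finitely many components of $M\setminus F$. We put $h=\id$ outside these. On each of them, say $(a,b)$, it suffices to find a suitable diffeomorphism $h$ of $[a,b]$ with the $r$-jet of $\id$ at both ends. We make the choices in the following order.

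Put $\rho=(b-a)/100$. Choose $\eps$ small enough for Lemma \ref{l:exit}, and for bridges of length at least $\rho$. The first part of that lemma gives a gap reaching within $\rho$ of $a$ and a gap reaching within $\rho$ of $b$. Either they coincide, or they are separated by a finite number $n\ge1$ of fixed points, none of which is $r$-flat. If $n\ge1$, put $\rho'=\rho/n$. Then choose $\eps'\le\eps$ small enough for Lemma \ref{l:exit} with $\rho'$ in place of $\rho$, and for bridges of length at least $\rho'$.

Reserve a length $5\rho$ at each end of $[a,b]$, and a length $10\rho'$ around each of the $n$ fixed points. Give length $\rho'$ to the bridges between two of these fixed points. Share the remaining length, which exceeds $2\rho$, equally between the first and the last bridge; these are one and the same bridge if the two gaps coincide.

All lengths and speeds are now fixed. Apply Lemma \ref{l:exit} at $a$, at $b$, and on both sides of each of the $n$ fixed points, using the same $\lambda$ on the two sides. Take the numbers $t_0$ so far out that \eqref{e:time} holds in every gap concerned. Joining the coordinates by bridges gives the required diffeomorphism of $[a,b]$.

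If $F=\emptyset$, then $M=S^1$ and $f$ has a finite number $n\ge1$ of fixed points. Put $\rho'=1/(20n)$. Use the second part of Lemma \ref{l:exit} on both sides of each fixed point, and join the coordinates by $n$ bridges of length $10\rho'$. The total length is $1$, so we obtain a diffeomorphism of the circle.
\end{proof}

\begin{proof}[Proof of Theorem A]
We saw in the introduction that distorted elements satisfy $V(f)=0$. Let $3\le r\le\infty$ and $f\in\DD^rM$.

If $M=S^1$ and the rotation number of $f$ is irrational, apply Lemma \ref{l:word} to $g=f^K$ for each $K\ge1$. The assumption of Lemma \ref{l:criterion} then holds with $\KK=\KK_0$ and $C=300$. So $f$ is distorted, and in particular $V(f)=0$.

Otherwise, some power of $f$ has fixed points. Neither distortion nor the vanishing of $V$ is affected by passing to a power, so we may assume that $f$ has fixed points. If $V(f)=0$, then every $f^K$ is flowable. For finite $r$, Lemma \ref{l:conj} gives conjugates of $f^K$ in every neighbourhood of $\id$. For $r=\infty$, apply that lemma in class $C^k$ with $k$ large, and approximate the conjugating map by a smooth one. When $M=\R$, all these maps can be taken in $\DD^r_J$, for a fixed interval $J$ containing the support of $f$ in its interior. Lemma \ref{l:criterion}, with $\KK=\{\id\}$ and $N=1$, shows that $f$ is distorted.

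Finally, let $2\le r<s\le\infty$ and $f\in\DD^sM$. If $f$ is distorted in $\DD^rM$, then $V(f)=0$. As $s\ge3$, it is distorted in $\DD^sM$. The converse holds because $\DD^sM\subset\DD^rM$.
\end{proof}

\end{document}
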